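# The KPZ equation for moving fronts in planar Hawkes networks and in the Ising–Kac model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two bistable particle systems on the infinite lattice $\varepsilon\mathbb Z^2$: the Hawkes network underlying the neural field equation, and the Glauber dynamics of the Ising–Kac model in a magnetic field. In both, a stable phase invades a metastable one along a front of speed $c\ne0$. We prove that on lengths $\varepsilon^{-2}$ and times $\varepsilon^{-4}$ the position of the front converges to the Cole–Hopf solution of the KPZ equation on the line, with explicit coefficients. The main tool is a corrected Cole–Hopf transform, which depends on the whole two-dimensional configuration. We also obtain the Brownian limit for one-dimensional fronts of arbitrary speed.

## 1. Introduction

### 1.1 The models

Let $W\in C_c^\infty(\mathbb R^2)$ be nonnegative, radial, of integral one, and supported in the open unit ball. Let $f:\mathbb R\to[0,1]$ be smooth, with bounded derivatives and $f'>0$. Assume that $f(v)-v$ has exactly three zeros $a_-<a<a_+$, and that $f'(a_\pm)<1<f'(a)$.

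Each site $z=(x,y)\in\varepsilon\mathbb Z^2$ carries a variable $\omega_t(z)\ge0$. Set
$$m_t=\varepsilon^2\sum_z\omega_t(z)\delta_z,\qquad u_t=W*m_t .$$
We treat two dynamics.

* **(H) Hawkes network.** The variable $\omega_t(z)$ decays by $\dot\omega=-\omega$, and increases by $1$ at rate $f(u_{t-}(z))$. Thus $u_t$ is the membrane potential of a network of spiking neurons.
* **(G) Glauber dynamics.** At rate one, $\omega_t(z)\in\{0,1\}$ is resampled as a Bernoulli variable of mean $f\big(u_{t-}(z)-\varepsilon^2W(0)\omega_{t-}(z)\big)$.

Both have finite range and bounded rates, so the graphical construction defines them on the whole lattice.

Both are approximated on bounded time intervals by $\partial_tm=-m+f(W*m)$. For $u=W*m$ this is the neural field equation $\partial_tu=-u+W*f(u)$. Put $W_k(x)=\int W(x,y)\cos(ky)\,dy$. By Ermentrout and McLeod [EM], there are a speed $c$ and an increasing profile $U$ with
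$$cU'-U+W_0*f(U)=0,\qquad U(\pm\infty)=a_\pm,\qquad U(0)=a .$$
The sign of $c$ is that of $\int_{a_-}^{a_+}(v-f(v))\,dv$. The corresponding profile for $m$ is $V(x)=\int_0^\infty e^{-s}f(U(x+cs))\,ds$. It satisfies $W_0*V=U$ and $cV'-V+f(U)=0$.

For $f(v)=\frac12(1+\tanh\beta(2v-1+\mathsf b))$, model (G) is the heat-bath dynamics of the Ising–Kac model at inverse temperature $\beta$ and field $\mathsf b+O(\varepsilon^2)$. Our hypotheses hold, with $c\neq0$, for every $\beta>1$ and every nonzero field below the spinodal value.

Let $\psi$ be the positive Schwartz solution of
$$-c\psi'-\psi+W_0*(f'(U)\psi)=0,\qquad \int\psi V'=1,$$
which is constructed in Lemma 2.1. Let $\Gamma=f(U)$ in model (H), and $\Gamma=f(U)(1-V)+(1-f(U))V$ in model (G). Define the positive constants
$$\nu=\frac12\iiint\psi(x)f'(U(x))\,y^2W(x-x',y)\,V'(x')\,dx\,dx'\,dy,\qquad \sigma^2=\int\Gamma\psi^2\,dx .$$

### 1.2 Results

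Let $H_0:\mathbb R\to\mathbb R$ be bounded and $\frac12$-Hölder. Let the $\omega_0(z)$ be independent and $[0,1]$-valued (Bernoulli in model (G)), with means $V(x-H_0(\varepsilon^2y))$. The position of the front is the level line
$$h_t(y)=\inf\{x\ge-\varepsilon^{-5}:u_t(x,y)\ge a\}\wedge\varepsilon^{-5}.$$
Some window is necessary here, because in infinite volume droplets nucleate far from the front.

**Theorem 1.** *Assume $c\ne0$, and consider either model. There are constants $c_1,c_2$, depending only on the model, $f$ and $W$, such that the following holds for every $T$, with $c_\varepsilon=c+c_1\varepsilon^2+c_2\varepsilon^4$.*

*(a) With probability $1-O(\varepsilon^p)$ for every $p$,*
$$|u_t(x,y)-U(x-h_t(y))|\le\varepsilon^{0.99}\qquad\text{for all }t\le T\varepsilon^{-4},\ |x|,|y|\le\varepsilon^{-5}.$$

*(b) The process $h_{t/\varepsilon^4}(y/\varepsilon^2)-c_\varepsilon t/\varepsilon^4$ converges in law, locally uniformly on $[0,T]\times\mathbb R$, to the Cole–Hopf solution of*
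$$\partial_tH=\nu\,\partial_y^2H+\frac c2(\partial_yH)^2+\sigma\dot{\mathcal W},\qquad H(0,\cdot)=H_0,$$
*where $\dot{\mathcal W}$ is space-time white noise. That is, $H=\lambda^{-1}\log Z$, where $\lambda=c/(2\nu)$ and $Z$ is the Itô solution of*
$$\partial_tZ=\nu\,\partial_y^2Z+\lambda\sigma Z\dot{\mathcal W},\qquad Z_0=e^{\lambda H_0}.\tag{1.1}$$

For the second result, take sites $\varepsilon^2\mathbb Z$ and $m_t=\varepsilon^2\sum_x\omega_t(x)\delta_x$. Let the kernel $W_0\in C_c^\infty(-1,1)$ be even, nonnegative and of integral one, with $W_0(0)>0$. Start from independent variables of means $V(x)$.

**Theorem 2.** *In dimension one, for any value of $c$, there is a constant $\bar v$ such that $h_{t/\varepsilon^2}-ct/\varepsilon^2$ converges in law to a Brownian motion with drift $\bar v$ and variance $\sigma^2$.*

### 1.3 Previous results

The mean-field limits go back to Chevallier, Duarte, Löcherbach and Ost [CDLO] for Hawkes processes, and to De Masi, Orlandi, Presutti and Triolo [DOPT] for Glauber dynamics.

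Luçon and Poquet [LP] proved Brownian wandering of the front for a one-dimensional Hawkes network, following work of Agathe-Nerine [AN] on the circle. They assume $c=0$, an exponential kernel, and clamped neurons outside a window. They pose the case $c\ne0$ as an open problem. Theorem 2 settles it for smooth compactly supported kernels, and for $c=0$ our $\sigma^2$ reduces to their formula. For moving fronts in one-dimensional stochastic PDEs, see [EFHP].

In two dimensions the closest results I know are these.

* Funaki, Landim and Sethuraman [FLS] obtain linear, Gaussian fluctuations for an immobile interface in Glauber–Kawasaki dynamics.
* Van den Bosch and Hupkes [BH] prove persistence of planar reaction-diffusion waves under transversally localized noise of amplitude $\varepsilon$, up to times almost $\varepsilon^{-4/3}$.
* De Rijk and van Winden [RW] derive the deterministic equation $\partial_tH=\nu\partial_y^2H+\frac c2(\partial_yH)^2$ for reaction-diffusion systems.

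A front between a stable and a metastable phase of a two-dimensional medium is the basic physical setting of the KPZ equation [KPZ], [QS, §1.1]. Existing derivations, such as [BG, AKQ, GJ, DT, HQ, Y], start from a one-dimensional height function or a directed model. To my knowledge, Theorem 1 is the first derivation from a two-dimensional system with fluctuating bulk phases, where the interface is not itself a Markov process. Like those derivations it is a weak-noise limit, and it says nothing about $t\to\infty$ at fixed $\varepsilon$.

### 1.4 Method and conventions

Seen from a point of the front, the configuration is $V+w$, with $w$ of size about $\varepsilon$. Over times $\varepsilon^{-4}$, all terms of the drift up to fourth order in $w$ matter. We construct a polynomial $\chi(w)$ of degree four such that $e^{\lambda h}\chi(w)$ solves the heat equation up to a martingale and negligible errors (Sections 2–4). A bootstrap keeps $w$ small (Section 5), and a martingale problem identifies the limit (Section 6).

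The construction is a perturbed test function argument in the sense of [PSV]. Approximate Cole–Hopf transforms for one-dimensional models appear in [DT, Y]. The splitting of the linear flow and the use of rotated fronts follow ideas from the deterministic theory [K, RW].

We write $\langle z\rangle=(1+|z|^2)^{1/2}$ and $e_1,e_2$ for the unit vectors, and $(\cdot,\cdot)$ for the duality pairing. Implicit constants never depend on $\varepsilon$. "W.o.p." means with probability $1-O(\varepsilon^p)$ for every $p$. We fix an even cutoff $\vartheta\in C_c^\infty(-1,1)$, with values in $[0,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Finally,
$$K=\varepsilon^{-10^{-5}},\qquad\rho=\varepsilon K^{60},\qquad\tau=\varepsilon^{-1/8},\qquad\varpi=\varepsilon^2\sum_{z\in\varepsilon\mathbb Z^2}\delta_z .$$

## 2. The linearized flow

For a distribution $w$ on $\mathbb R^2$, an integer $r\ge0$ and $\gamma\ge0$, put
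$$|w|_{z,r}=\sup\{|(w,\varphi)|:\varphi\in C_c^\infty(B(z,2)),\ \|\varphi\|_{C^r}\le1\},\qquad\|w\|_{\gamma,r}=\sup_z\langle z\rangle^{-\gamma}|w|_{z,r}.$$
Let $E_{\gamma,r}$ be the associated Banach space, and $E_\gamma=\bigcup_rE_{\gamma,r}$. We omit $r$ from the norms when $r=5$. Every derivative of $W*w$ at $z$ is $O(|w|_{z,r})$. Poisson summation gives $\|\varpi-1\|_0\lesssim\varepsilon^5$, and the same holds for translates of $\varpi$.

The linearization in the moving frame is
$$L=c\partial_x-1+J,\qquad Jw=f'(U)\,W*w .$$
It satisfies $LV'=0$. With $\Theta_tw=e^{-t}w(\cdot+cte_1)$, the Dyson series defines $e^{tL}$ on each $E_{\gamma,r}$. On functions $v(x)e^{iky}$, $L$ acts as $L_k=c\partial_x-1+J_k$, where $J_kv=f'(U)W_k*v$.

**Lemma 2.1.** *There is $k_0>0$ with the following property. For $|k|\le k_0$ there are a real number $\mu(k)$ and real Schwartz functions $\phi_k,\psi_k$, all smooth and even in $k$, with*
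$$L_k\phi_k=\mu(k)\phi_k,\qquad L_k^*\psi_k=\mu(k)\psi_k,\qquad(\psi_k,\phi_k)=1 .$$
*Here $\phi_0=V'>0$, $\psi_0=\psi>0$, and $\mu(k)=-\nu k^2+O(k^4)\le-\nu k^2/2$.*

*Using the Fourier transform in $y$, define*
$$\widehat{\mathcal Aw}(k)=\vartheta(k/k_0)\,(\psi_k,\hat w(\cdot,k)),\quad\widehat{\mathcal Eg}(x,k)=\vartheta(k/k_0)\phi_k(x)\hat g(k),\quad\hat p_t(k)=\vartheta(2k/k_0)e^{t\mu(k)} .$$
*Put $\Sigma_tw=\mathcal E(p_t*\mathcal Aw)$ and $R_t=e^{tL}-\Sigma_t$. Then for all $\gamma,r$, uniformly in $z$,*
$$|R_tw|_{z,r}\lesssim e^{-t/C}\sup_{z'}\langle z-z'\rangle^{-\gamma}|w|_{z',r}.\tag{2.1}$$

*Proof.* We first work on $C_0(\mathbb R)$. Write $f'(U)$ as a compactly supported function plus a function with values in $[0,1-1/C]$. Since $|W_k|\le W_0$, this shows that $L_k$ is a compact perturbation of the generator of an exponentially stable semigroup. So $e^{tL_k}$ is quasi-compact: it decays exponentially apart from finitely many eigenvalues of finite multiplicity [EN, §V.3].

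Since $W_0>0$ near $0$, the operator $Q=e^{L_0}$ maps nonzero nonnegative functions to strictly positive ones. It fixes $V'$, so $V'>0$. By the Krein–Rutman theorem, $Q^*$ has a positive eigenmeasure $\psi$ for the spectral radius. Pairing with $V'$ shows that this radius is $1$. The measure $\psi$ has full support.

Suppose that $L_kv=\alpha v$, with $k$ real, $\operatorname{Re}\alpha\ge0$ and $v\ne0$. Then $|v|\le|e^{L_k}v|\le Q|v|$, and pairing with $\psi$ shows that both inequalities are equalities. In particular $|v|>0$ everywhere.

If $k\neq0$, then $|W_k|<W_0$ wherever $W_0>0$. The Dyson series then makes the second inequality strict, which is a contradiction. If $k=0$, equality forces $v$ to have constant argument, so $\alpha=0$. Nonzero elements of $\ker L_0$ vanish nowhere, so this kernel is one-dimensional. There is no Jordan block, because $(\psi,V')>0$.

The family $e^{-\theta x}L_ke^{\theta x}$ is a bounded perturbation of $L_0$, analytic in $(k,\theta)$ and even in $k$. Also $\|J_k\|$ decays rapidly in every horizontal strip. Analytic perturbation theory gives $\mu,\phi_k,\psi_k$, with
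$$\mu(k)=(\psi,(J_k-J_0)V')+O(k^4)=-\nu k^2+O(k^4).$$
Together with Duhamel's formula and Cauchy's estimates, it also gives, for every $j$,
$$\big\|\partial_k^j\big(e^{tL_k}-\hat p_t(k)\,\phi_k\otimes\psi_k-\Theta_t\big)\big\|\lesssim e^{-t/C}\langle k\rangle^{-2}.$$
For imaginary $\theta$ the conjugation is an isometry. By analytic continuation in $\theta$ (the Combes–Thomas argument), the same statements hold on $e^{\pm\theta x}C_0$ for a small $\theta>0$, with the same $\mu,\phi_k,\psi_k$.

Thus $\phi_k$ and $\psi_k$ decay exponentially. The identity $\phi_k=\int_0^\infty e^{-\mu t}\Theta_tJ_k\phi_k\,dt$ and its analogue for $L_k^*$ show that they are Schwartz, and that $\psi>0$.

Inverting the Fourier transform gives (2.1) for continuous functions, with local supremum norms in place of $|\cdot|_{z,r}$. For distributions use
$$R_t=R_0e^{tL}=R_0\Theta_t+\int_0^tR_{t-s}J\Theta_s\,ds,$$
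together with the fact that $J$ and $\Sigma_0$ are smoothing. ∎

The operators $\mathcal A$ and $\mathcal E$ commute with translations in $y$ and have Schwartz kernels. Moreover $\mathcal AV'=1$, $\mathcal E1=V'$ and $\mathcal Ey=yV'$. Define
$$\ell(w)=-\frac{W*w(0)}{U'(0)},\qquad\Pi w=w+\ell(w)V',\qquad S_t=\Pi e^{tL}.$$
Call $w$ *pinned* if $\ell(w)=0$. Then $\Pi$ is the projection onto pinned distributions along $V'$.

**Lemma 2.2.** *Let $0\le\gamma\le\gamma'\le1$.*

*(a) $\|S_tw\|_{\gamma',r}\lesssim\langle t\rangle^{-(\gamma'-\gamma)/2}\|w\|_{\gamma,r}$.*

*(b) The number $\theta=(p_t*\mathcal Aw)(0)$ satisfies*
$$|\theta|\lesssim\langle t\rangle^{\gamma/2}\|w\|_\gamma,\qquad\sup_x|\Sigma_tw-\theta V'|_{(x,0)}\lesssim\langle t\rangle^{(\gamma-1)/2}\|w\|_\gamma .$$

*(c) $\int\|\Pi\Sigma_t\delta_z\|_{5/8,r}^2\,dz\lesssim\langle t\rangle^{-9/8}$.*

*Proof.* Put $\mathsf t=\langle t\rangle^{1/2}$. Rescaling in Fourier space gives $|p_t^{(i)}(y)|\lesssim\mathsf t^{-1-i}\langle y/\mathsf t\rangle^{-j}$ for all $i,j$. Let $g=p_t*\mathcal Aw$, so that $\Sigma_tw-g(0)V'=\mathcal E(g-g(0))$.

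If $\|w\|_{\gamma,r}\le1$, then $|g^{(i)}(y)|\lesssim\mathsf t^{-i}(\mathsf t+|y|)^\gamma$. Hence
$$|g(y)-g(0)|\lesssim\min(1,|y|/\mathsf t)\,(\mathsf t+|y|)^\gamma\lesssim\mathsf t^{\gamma-\gamma'}|y|^{\gamma'}.$$
With (2.1) this gives (a), and the case $\gamma'=1$ gives (b).

For $w=\delta_{(x,y)}$ we have $|g^{(i)}(y')|\lesssim\langle x\rangle^{-1}\mathsf t^{-1-i}\langle(y'-y)/\mathsf t\rangle^{-2}$. Treating $|y'|\le\mathsf t$ and $|y'|>\mathsf t$ separately, we get
$$\sup_{y'}\langle y'\rangle^{-5/8}|g(y')-g(0)|\lesssim\langle x\rangle^{-1}\,\mathsf t^{-1}(\mathsf t+|y|)^{-5/8}.$$
Squaring and integrating gives (c). ∎

## 3. Polynomial observables

An *$n$-form on $E_\gamma$* is a real symmetric $n$-linear functional that is bounded on $E_{\gamma,r}$ for every $r$ and vanishes when one argument is $V'$. We write $G(w)=G(w,\dots,w)$. A multilinear functional given on pinned distributions is regarded as a form by composing it with $\Pi$. A form is *local* if it is a form on every $E_\gamma$. *Even* refers to the reflection $y\mapsto-y$.

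A *polynomial of degree $n$* is a finite sum of terms $\varepsilon^{2j}G(w)$, where $G$ is an $i$-form and $2j+i=n$. Its norms are those of the forms $G$. Define
$$\mathcal LF(w)=DF(w)[Lw],\qquad\partial F(w)=DF(w)[\partial_yw],$$
$$\mathcal T_tF(w)=\frac12\int\Gamma(x)\,D^2F(w)[S_t\delta_z,S_t\delta_z]\,dz .$$

Sums over sites are controlled by the next lemma. It is a version of the classical fact that multilinear forms on $c_0$ have summable diagonals [AG].

**Lemma 3.1.** *Let $G$ be $l$-linear, with norm $\|G\|_{\gamma,r}<\infty$ on each $E_{\gamma,r}$. Then $G^\Delta(z)=G(\delta_z,\dots,\delta_z)$ is smooth, and*
$$\sum_{j\in\mathbb Z^2}\langle j\rangle^\gamma\|G^\Delta\|_{C^r(B(j,2))}\lesssim\|G\|_{\gamma,r}.$$
*In particular $|(\kappa,G^\Delta)|\lesssim\|G\|_{\gamma,r}\|\kappa\|_{\gamma,r}$.*

*Proof.* Smoothness holds because $z\mapsto\delta_z$ is $C^r$ into $E_{0,r+1}$. Fix multi-indices $|\alpha_i|\le r$, finitely many points $z_j\in B(j,2)$, and signs $s_j$. Let $\varsigma_j^i$, $2\le i\le l$, be independent random signs. Put
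$$v_1=\sum_js_j\langle j\rangle^\gamma\varsigma_j^2\cdots\varsigma_j^l\,\partial^{\alpha_1}\delta_{z_j},\qquad v_i=\sum_j\varsigma_j^i\,\partial^{\alpha_i}\delta_{z_j}\quad(i\ge2).$$
All $\|v_i\|_{\gamma,r}$ are bounded, and
$$\mathbb E\,G(v_1,\dots,v_l)=\sum_js_j\langle j\rangle^\gamma G(\partial^{\alpha_1}\delta_{z_j},\dots,\partial^{\alpha_l}\delta_{z_j}).$$
Now optimize over $s_j$ and $z_j$. ∎

In $\mathcal T_t$, split $S_t=\Pi\Sigma_t+\Pi R_t$. Terms containing $R_t$ are exponentially small, by Lemma 3.1 and (2.1). Lemma 2.2(c) bounds the remaining term. Therefore
$$\|\mathcal T_tF\|_{5/8,r}\lesssim\langle t\rangle^{-9/8}\|F\|_{5/8,r}.\tag{3.1}$$

The *symbol* of a local $n$-form is the smooth compactly supported function
$$G^\sharp(k_1,\dots,k_n)=G(\mathcal Ee^{ik_1y},\dots,\mathcal Ee^{ik_ny}).$$
It is symmetric and vanishes when some $k_i=0$. If $G$ is even, its symbol is real and even. Near $k=0$, the operator $\mathcal L$ multiplies the symbol by $\sum\mu(k_j)$, and $\partial$ multiplies it by $i\sum k_j$.

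Conversely, take a smooth, real, even, symmetric germ at $0$ that vanishes when some $k_i=0$. It is the germ of the symbol of the even local form $\int\mathsf K(y_1,\dots,y_n)\prod\mathcal Av_i(y_i)\,dy$, where $\mathsf K$ is the inverse Fourier transform of the germ times a cutoff.

**Lemma 3.2.** *Let $G$ be a local $n$-form with $G^\sharp(k)=O(|k|^q)$. For all $\gamma_i\ge0$,*
$$|G(S_tv_1,\dots,S_tv_n)|\lesssim\langle t\rangle^{(\sum\gamma_i-q)/2}\prod\|v_i\|_{\gamma_i,r}.$$
*Hence, if $\sum\gamma_i<q-2$, the corrector $F=\int_0^\infty G\circ S_t\,dt$ is bounded on $\prod E_{\gamma_i,r}$ and solves $\mathcal LF=-G$. If $G^\sharp$ vanishes near $0$, the corrector is local.*

*Proof.* We may replace $S_t$ by $\Sigma_t+R_t$. Terms containing $R_t$ are exponentially small, since $\Sigma_t$ grows at most polynomially.

The remaining term is $\int\mathsf K_t(y)\prod\mathcal Av_i(y_i)\,dy$, where $\int\mathsf K_t(y)e^{ik\cdot y}dy=G^\sharp(k)\prod\hat p_t(k_i)$. The derivatives of order $j$ of this function of $k$ have $L^1$ norm $O(\mathsf t^{j-q-n})$. So $|\mathsf K_t(y)|\lesssim\mathsf t^{-q-n}\langle y/\mathsf t\rangle^{-j}$ for every $j$, which gives the bound. Finally, $\mathcal L(G\circ S_t)=\frac d{dt}G\circ S_t$. ∎

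## 4. The corrected Cole–Hopf transform

### 4.1 The generator seen from the front

For $v$ near $0$ in $E_{\gamma,r}$, let $\eta(v)$ be the small root of $U(\eta)+W*v(\eta,0)=a$. It is smooth, and $D\eta(0)=\ell$. For a polynomial $F$ on $E_\gamma$ put
$$\hat F(v)=e^{\lambda\eta(v)}F\big((V+v)(\cdot+\eta(v)e_1)-V\big).$$
Translation is $C^j$ from $E_{\gamma,r}$ to $E_{\gamma,r+j+1}$, and $F$ is bounded for every $r$. So $\hat F$ is smooth near $0$, and each of its derivatives is bounded there. If $F$ has degree $n$, the Taylor series of $\hat F$ is $F$ plus terms of higher degree. For small pinned $w$,
$$\hat F(w)=F(w),\qquad D\hat F(w)[\partial_x(V+w)]=-\lambda F(w).\tag{4.1}$$

Call $w$ *admissible* if it is pinned, $\|w\|_{1/2}\lesssim\rho$, and $m=V+w$ is a translate of a configuration. In this section $\varpi$ denotes the correspondingly translated lattice measure, and $u=W*m$. Let $\iota=0$ in model (H) and $\iota=1$ in model (G). The rates of upward and downward jumps, multiplied by $\varepsilon^2$, are the measures
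$$\kappa_+=f(u)(\varpi-\iota m),\qquad\kappa_-=\iota\big(1-f(u-\varepsilon^2W(0))\big)m .$$
They satisfy $0\le\kappa_\pm\le\varpi$.

The configuration seen from the front at height $y$ is
$$w_t^y=m_t\big(\cdot+(h_t(y),y)\big)-V.$$
Consider the observable $e^{\lambda(h_t(y)-ct)}F(w_t^y)$. Its $j$-th derivative in $y$ is obtained by replacing $F$ with
$$\mathcal D^jF(w)=\frac{d^j}{ds^j}\hat F\big(w(\cdot+se_2)\big)\Big|_{s=0}.$$
By (4.1), its drift is obtained by replacing $F$ with
$$\mathcal GF(w)=D\hat F(w)[c\partial_xm-(1-\iota)m]+\varepsilon^{-2}\sum_\pm\int\big(\hat F(w\pm\varepsilon^2\delta_z)-\hat F(w)\big)\kappa_\pm(dz).$$
By Taylor's formula, $\mathcal D^jF$ equals $\partial^jF$, plus polynomials of higher degree on the same $E_\gamma$, plus $O(\rho^5)$. The analogue for $\mathcal G$ is as follows.

**Lemma 4.1.** *Let $F=1$ and $n=0$, or let $F$ have degree $n\in\{1,\dots,4\}$ and $F(0)=0$. Assume that $F$ is local if $n\le2$, a polynomial on $E_{5/4}$ if $n=3$, and a polynomial on $E_{5/8}$ if $n=4$. Then for admissible $w$,*
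$$\mathcal GF=(\mathcal L+\varepsilon^2\mathcal T_0)F+\sum_{j=n+1}^4F_j+O(\rho^{17/4}).$$
*Here $F_j$ has degree $j$ and does not depend on the position of the lattice. It is local if $n\le2$, and a polynomial on $E_{5/8}$ if $n=3$. It is even if $F$ is. The constant in the error is linear in a norm of $F$.*

*Proof.* Set $q=\frac{17}4-(n-1)_+$. In every case $F$ is bounded on $E_{q/2}$. On that space, for $l\ge1$,
$$\varepsilon^{2l-2}\|D^l\hat F(w)\|\lesssim\varepsilon^{2l-2}\rho^{(n-l)_+}\le\rho^{(n-1)_+}.\tag{4.2}$$

Expand each jump to third order. For $|z|\ge1$, the distribution $w+s\delta_z$ is pinned, so $\hat F(w+s\delta_z)$ is a polynomial in $s$ and Lemma 3.1 sums the remainders. There are $O(\varepsilon^{-2})$ other sites. Thus
$$\mathcal GF=D\hat F(w)[\kappa_1]+\sum_{l=2,3}\frac{\varepsilon^{2l-2}}{l!}\big(\kappa_l,(D^l\hat F(w))^\Delta\big)+O(\varepsilon^6),$$
where $\kappa_l=\kappa_++(-1)^l\kappa_-$ for $l=2,3$, and
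$$\kappa_1=c\partial_xm-m+f(u)\varpi+\iota\big(f(u-\varepsilon^2W(0))-f(u)\big)m .$$

We expand the $\kappa_l$ in three steps.

1. Replace $f$ by its Taylor polynomial at $U$ of degree $<q$. The remainder for an increment $v$ is $O(|v|^q)$ for all real $v$, and it multiplies a measure dominated by $\varpi$. This costs $O(\rho^q)$ in $E_{q/2}$.
2. Replace $\varpi$ by $1$. This costs $O(\varepsilon^5)$ in $E_{q/2}$.
3. Write $m=V+w$ and discard the monomials in $(w,\varepsilon)$ of degree $>q$. They occur only in model (G), where $|w|_z\lesssim\min(1,\rho\langle z\rangle^{1/2})$. So they are also $O(\rho^q)$ in $E_{q/2}$.

By (4.2), the total cost is $O(\rho^{17/4})$. Finally, Taylor expand $\hat F$ and discard all terms of total degree at least $5$.

The lowest term of $\kappa_1$ is $Lw$, and that of $\kappa_2$ is $\Gamma$. This identifies the part of degree $n$. When $n=3$, the terms of degree $4$ use only the parts of $\kappa_l$ that are at most quadratic in $w$, and these map $E_{5/8}$ into $E_{5/4}$. All the resulting expressions commute with the reflection in $y$. ∎

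### 4.2 Construction of the correctors

**Proposition 4.2.** *There are constants $c_1,c_2$ and polynomials $\chi=1+\chi_1+\dots+\chi_4$, $B=\nu+B_1+B_2$ and $B_3$, indexed by degree, such that for admissible $w$,*
$$\mathcal G\chi-\lambda(c_1\varepsilon^2+c_2\varepsilon^4)\chi-\mathcal D^2B-\mathcal DB_3=O(\varepsilon^{4.01}).\tag{4.3}$$
*The polynomials $\chi_1,\chi_2,B_1,B_2$ are local, and $\chi_3,B_3$ are polynomials on $E_{5/4}$. The forms in these six do not depend on $\varepsilon$. The polynomial $\chi_4$ has norms $O(\tau)$ on $E_{5/8}$.*

*Proof.* Expand the left side of (4.3) by Lemma 4.1. Its part of degree $n$ is
$$(\mathcal L+\varepsilon^2\mathcal T_0)\chi_n+G_n-\begin{cases}\partial^2B_1&n=1,\\ \partial^2B_2+\lambda c_1\varepsilon^2&n=2,\\ \partial B_3&n=3,\\ \lambda c_2\varepsilon^4&n=4,\end{cases}$$
where $G_n$ is determined by the choices in lower degrees. The choices below make $G_1,G_2,G_3$ local and even, and $G_4$ a polynomial on $E_{5/8}$.

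**Degree 1.** Here $G_1(w)=\lambda\ell(Lw-\nu\partial_y^2w)$. Near $0$ its symbol is $\lambda\ell(\phi_ke^{iky})(\mu(k)+\nu k^2)=O(k^4)$. Choose $B_1$ with symbol $-G_1^\sharp/k^2$ near $0$. Then the symbol of $G_1-\partial^2B_1$ vanishes near $0$. Let $\chi_1$ be its local corrector from Lemma 3.2.

**Degree 2.** Write $G_2=G(w,w)+\text{const}\cdot\varepsilon^2$. By construction, $G$ is the lowest Taylor term, on pinned $w$, of the noiseless expression
$$\mathcal Q(w)=D\hat F(w)[c\partial_xm-m+f(W*m)]-\mathcal D^2(\nu+B_1)(w),\qquad F=1+\chi_1 .$$
That is, $\mathcal Q(w)=G(w,w)+O(\|w\|_1^3)$.

We evaluate $\mathcal Q$ on the rotated front
$$m=V+w_p=V\Big(\frac{x-py}{\sqrt{1+p^2}}\Big).$$
Since $W$ is radial, $w_p$ is pinned and $-m+f(W*m)=-c\sqrt{1+p^2}\,\partial_xm$. Translating $m$ by $s$ in $y$ is the same as translating it by $-ps$ in $x$. So (4.1) gives
$$\mathcal Q(w_p)=\lambda c\big(\sqrt{1+p^2}-1\big)F(w_p)-\lambda^2p^2\big(\nu+B_1(w_p)\big)=O(p^3),$$
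where the quadratic terms cancel because $\lambda=c/(2\nu)$. Also $\|w_p\|_1=O(p)$ and $\|w_p+pyV'\|_2=O(p^2)$. It follows that $G(yV',yV')=0$.

Hence $G^\sharp=k_1k_2\tilde G$, with $\tilde G$ smooth and $\tilde G(0)=0$. Put $k_\pm=k_1\pm k_2$. By symmetry and evenness, $\tilde G$ and $\mu(k_1)+\mu(k_2)$ are even in each of $k_+$ and $k_-$. Their quotient on the line $k_+=0$ is therefore a smooth even germ $\alpha(k_-)$, and
$$\tilde G=\alpha(k_-)\big(\mu(k_1)+\mu(k_2)\big)+k_+^2\,\beta(k_+,k_-),$$
with $\beta$ smooth and even in each variable.

Choose $\chi_2^0$ and $B_2$ with symbols $-k_1k_2\alpha$ and $-k_1k_2\beta$ near $0$. Then the symbol of $G+\mathcal L\chi_2^0-\partial^2B_2$ vanishes near $0$. Add its local corrector to $\chi_2^0$ to obtain $\chi_2$. What remains in degree $2$ is a constant times $\varepsilon^2$, and we choose $c_1$ to cancel it.

**Degree 3.** Now $G_3$ is a cubic form $G$ plus $\varepsilon^2$ times a linear form. The quotient $G^\sharp/(k_1k_2k_3)$ is smooth, symmetric and odd. So it equals a multiple of $k_1+k_2+k_3$, up to $O(|k|^3)$. For a suitable multiple $B_3^0$ of $\ell(\partial_yw)^3$, the symbol of $G-\partial B_3^0$ is therefore $O(|k|^6)$.

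Let $\chi_3^0$ be its corrector. By Lemma 3.2 it is bounded whenever $\sum\gamma_i<4$. In particular it is bounded on $(E_{5/4})^3$ and on $E_0\times E_0\times E_3$. By Lemma 3.1, $\mathcal T_0\chi_3^0$ is a form on $E_3$. So what remains in degree $3$ is $\varepsilon^2G'(w)$, where $G'$ is an even linear form on $E_3$.

Write $G'=G'R_0+G'\Sigma_0$, and let $\mathcal Ig(y)=\int_0^yg$. Define
$$\chi'=\int_0^\infty G'R_t\,dt,\qquad B'(w)=G'\big(\mathcal E\mathcal I(p_0*\mathcal Aw)\big).$$
Both are forms on $E_2$. Indeed $R_tV'=0$, and $B'(V')=G'(yV')=0$ by evenness. They satisfy $\mathcal L\chi'=-G'R_0$ and $\partial B'=G'\Sigma_0$. So $\chi_3=\chi_3^0+\varepsilon^2\chi'$ and $B_3=B_3^0+\varepsilon^2B'$ cancel degree $3$.

**Degree 4.** Solve $\dot F_t=\varepsilon^2\mathcal T_tF_t$ with $F_0=G_4$. The iteration terminates after two steps, because $\mathcal T_t$ removes two arguments. By (3.1), the $F_t$ are uniformly bounded polynomials of degree $4$ on $E_{5/8}$, and
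$$F_t(0)=\varepsilon^4\big(\lambda c_2+O(\langle t\rangle^{-1/8})\big)$$
for some constant. This defines $c_2$.

The polynomials $G^t=F_t\circ S_t$ satisfy $\frac d{dt}G^t=(\mathcal L+\varepsilon^2\mathcal T_0)G^t$. Put
$$\chi_4=\int_0^\tau\big(G^t-G^t(0)\big)\,dt .$$
By Lemma 2.2(a), $\chi_4$ has norms $O(\tau)$, and $\|S_\tau w\|_{5/8}\lesssim\tau^{-1/16}\rho$. Every nonconstant term of $F_\tau$ has at least two arguments. So the part of degree $4$ equals
$$G^\tau(w)-\lambda c_2\varepsilon^4=O(\tau^{-1/8}\rho^4).$$

The total error is $O(\tau^{-1/8}\rho^4+\tau\rho^{17/4})$. Since $\rho=\varepsilon^{0.9994}$, this is $O(\varepsilon^{4.01})$. ∎

Note that $\chi(w)=1+O(\rho)$ for admissible $w$. We also need the jumps of $\chi$.

**Lemma 4.3.** *There is a Schwartz function $j_0$ with $\int j_0(x,y)\,dy=-\lambda\psi(x)$ such that, for admissible $w$,*
$$\frac{\hat\chi(w\pm\varepsilon^2\delta_z)-\chi(w)}{\varepsilon^2\chi(w)}=\pm j_0(z)+e^\pm(z),$$
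*where*
$$\int|e^\pm|\,d\varpi\lesssim\rho,\qquad|e^\pm(z)|\lesssim\rho\langle z\rangle^{-5/4}+\tau\rho^3\langle z\rangle^{-5/8}.$$

*Proof.* Let $\Psi=\lambda\ell+\chi_1$ and $j_0(z)=\Psi(\delta_z)$. This function is Schwartz by Lemma 3.1. For $|z|<1$ the bounds follow from Taylor's formula. For $|z|\ge1$, expand the polynomial $\chi$ and apply Lemma 3.1, with $\gamma=5/8$ for $\chi_4$ and $\gamma=5/4$ for the other terms.

The equation in degree $1$ reads $\Psi(Lv)=(\lambda\nu\ell+B_1)(\partial_y^2v)$. If $v$ does not depend on $y$, it follows that
$$\Psi(v)=\lim_{t\to\infty}\Psi(e^{tL}v)=(\psi,v)\Psi(V')=-\lambda(\psi,v).$$
This identifies $\int j_0\,dy$. ∎

## 5. The front persists up to time $\varepsilon^{-4}$

We use the Burkholder–Rosenthal inequality. For a martingale $N$ started at $0$, with predictable bracket $\operatorname{br}(N)$, and for $p\ge2$,
$$\mathbb E\sup|N|^p\lesssim\mathbb E\operatorname{br}(N)^{p/2}+\mathbb E\sup|\Delta N|^p.\tag{5.1}$$
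In particular, if the bracket is at most $\alpha^2$ and the jumps are at most $\alpha$, then $\sup|N|\le K\alpha$ w.o.p.

Let $t_n=n\varepsilon$, and fix a time $t_*$ of this form in $(T\varepsilon^{-4},T\varepsilon^{-4}+1]$.

### 5.1 The noise

Define $\tilde m$ by $\partial_t\tilde m=-\tilde m+f(u_t)$ and $\tilde m_0(z)=V(x-H_0(\varepsilon^2y))$. Then $0\le\tilde m\le1$ and $|\partial_t\tilde m|\le1$. Put $\xi=m-\tilde m$. We claim that w.o.p.
$$|\xi_t|_z\le\varepsilon K\langle\varepsilon^{20}z\rangle^{1/4}\qquad\text{for all }z\in\mathbb R^2,\ t\le t_*.\tag{5.2}$$

Let $N$ be the martingale part of $m$. Then
$$\xi_t=e^{-t}\xi_0+\int_0^te^{s-t}\,dN_s+\int_0^te^{s-t}\big[f(u_s)(\varpi-1)+O(\varepsilon^2)\varpi\big]ds .$$
Tested against a bounded function on $B(z,2)$, $N$ has jumps $O(\varepsilon^2)$ and bracket rate $O(\varepsilon^2)$. Expand test functions in Fourier series and apply (5.1). The supremum of $|\cdot|_z$ of the stochastic integral over any unit time interval is then $O(\varepsilon)$ in every $L^p$. The same holds for $\xi_0$, by independence and the Hölder bound on $H_0$.

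The measure $m_t$ differs from the stochastic integral by a measure dominated by $C\varpi$. So local suprema of $\nabla u_t$ have bounded moments, and the Riemann sum error $|f(u_s)(\varpi-1)|_z$ is also $O(\varepsilon)$ in $L^p$. A union bound over unit cubes gives (5.2).

From now on we condition on the event that (5.2) holds at time $0$.

### 5.2 The stopping time

Put
$$M=K^7,\qquad\mathsf r_*=\varepsilon^{-2}K^{-6},\qquad\Lambda_n=\varepsilon^{-20}-n\varepsilon^{-10}.$$
Then $\Lambda_n\ge\varepsilon^{-20}/2$ for $t_n\le t_*$. Let $g_t=\lambda(h_t-c_\varepsilon t)$. For $i=1,2$, let $\mathbf B_i(t,\Lambda)$ be the statement that the following hold whenever all coordinates involved lie in $[-\Lambda,\Lambda]$:

* (B1) $|m_t-V(\cdot-h_t(y))|_{(x,y)}\le i\rho$;
* (B2) $|h_t(y)-h_t(y')|\le i\rho\langle y-y'\rangle^{1/2}$;
* (B3) $|g_t(y)|\le iM$;
* (B4) $g_t(y+\mathsf r)+g_t(y-\mathsf r)-2g_t(y)\ge-i$ for $0\le\mathsf r\le\mathsf r_*$.

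We use the following consequence of $U'>0$ and the implicit function theorem.

**(P)** Suppose that $|x_0|\le\varepsilon^{-5}/2$, and that $|m_t-V(\cdot-x_0)|_{(x,y)}\le\alpha$ for all $|x|\le\varepsilon^{-5}$, with $\alpha$ small. Then $h_t(y)$ is the only solution of $u_t(\cdot,y)=a$ in this range, $h_t$ is smooth near $y$, and $|h_t(y)-x_0|+|\partial_yh_t(y)|\lesssim\alpha$.

By (P) and (5.2), $h_0(y)=H_0(\varepsilon^2y)+O(\varepsilon K)$, and $\mathbf B_1(0,\Lambda_0)$ holds.

Let $\zeta$ be the minimum of $t_*$, the first time at which (5.2) fails, and the first $t_n$ at which $\mathbf B_1(t_n,\Lambda_n)$ fails. Only one site jumps at a time, so (5.2) holds on $[0,\zeta]$ up to a factor $2$.

**Proposition 5.1.** *W.o.p., $\zeta=t_*$.*

Up to time $\zeta$, the measure $m$ changes by $O(\varepsilon K)=o(\rho)$ between consecutive grid times, inside the box. By (P), so does $h$. Hence
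$$\mathbf B_2(s,\Lambda_{n-1})\text{ holds for all }s\le t_n\wedge\zeta .\tag{5.3}$$
In particular, the proposition implies Theorem 1(a).

To prove the proposition, fix $n\ge1$ and $t=t_n$. It suffices to show that w.o.p., uniformly in $n$, the event $\zeta\ge t$ implies $\mathbf B_1(t,\Lambda_n)$. This occupies the rest of the section.

### 5.3 Short scales

This step is deterministic. Assume $\zeta\ge t$, fix $|y_1|\le\Lambda_n$, and set
$$s_0=(t-K^{40})_+,\qquad x_s=h_{s_0}(y_1)+c(s-s_0).$$
By (5.3) and the equation for $V$,
$$(\partial_s+c\partial_x)W*\tilde m_s=W*\big(c\partial_x\tilde m_s-\tilde m_s+f(u_s)\big)=O(\rho)$$
at $(x_s,y_1)$. Thus $u_s(x_s,y_1)=a+O(\rho K^{40})$, and (B1) gives
$$|h_s(y_1)-x_s|\lesssim\rho K^{40}\qquad(s_0\le s\le t).\tag{5.4}$$

The function $v_s=\tilde m_s(\cdot+(x_s,y_1))-V$ solves $\partial_sv=Lv+e$, where
$$e=f(U+W*v+W*\xi)-f(U)-f'(U)W*v$$
and $\xi$ is translated in the same way. Let $z'=(x',0)$ with $|x'|\le\Lambda_n+\varepsilon^{-9}$. For all $z$ we have
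$$|v_{s_0}|_z\lesssim\rho\langle z-z'\rangle^{1/2},\qquad|v_s|_z\lesssim\rho K^{40}\langle z-z'\rangle^{1/2},\qquad|e_s|_z\lesssim\varepsilon K\langle z-z'\rangle .$$
Inside the box of size $\Lambda_{n-1}$, the first two bounds follow from (5.3) and (5.4). Outside it they hold because $v$ is bounded and $|z-z'|\gtrsim\varepsilon^{-10}$. The third follows from the second, from (5.2), and from $\rho^2K^{80}\le\varepsilon$. If $s_0=0$, the first bound holds with $\varepsilon K$ in place of $\rho$.

Apply Duhamel's formula. Use Lemma 2.2(b) for $\Sigma$ and (2.1) for $R$, with $\gamma=\frac12$ for $v_{s_0}$ and $\gamma=1$ for $e$. We obtain a number $\theta=O(\rho K^{80})$, independent of $x'$, with
$$|v_t-\theta V'|_{z'}\lesssim\rho K^{-10}+\varepsilon K^{41}\lesssim\rho K^{-10}.$$
Since $V+\theta V'=V(\cdot+\theta)+O(\theta^2)$, property (P) gives
$$|m_t-V(\cdot-h_t(y_1))|_{(x,y_1)}+|\partial_yh_t(y_1)|\lesssim\rho K^{-10}\qquad(|x|\le\Lambda_n).$$
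This proves (B1) with $i=1$. It also proves (B2) with $i=1$ when $|y-y'|\le K^{18}$.

### 5.4 The approximate stochastic heat equation

For $s\le t\wedge\zeta$ and $|y|\le\Lambda_n+\varepsilon^{-9}$, the distribution $w_s^y$ is admissible. This follows from (B1) and (B2) inside the box, and from (5.2) outside it. Define
$$A_s(y)=e^{g_s(y)}\chi(w_s^y)=e^{g_s(y)}(1+O(\rho)).$$

Itô's formula applies to $A_s(y)$. To see this, freeze the sites outside a large ball and let its radius tend to infinity. The configurations converge in $E_{5/8}$ by (5.2), and the sums over sites converge by Lemma 3.1. Proposition 4.2 then gives
$$dA=\Big[\nu\,\partial_y^2A+\sum_{j=0}^2\partial_y^j(b_jA)\Big]ds+d(\text{martingale}),\tag{5.5}$$
where
$$|b_0|\lesssim\varepsilon^{4.01},\qquad|b_1|\lesssim\rho^3,\qquad|b_2|\lesssim\rho .$$

A jump at $z$ multiplies $A_s(y)$ by $1+\varepsilon^2j_s^\pm(z,y)$. Here $j_s^\pm(z,y)$ is the quantity in Lemma 4.3, evaluated at $z-(h_s(y),y)$. For $\varphi$ supported in an interval of length $2\varepsilon^{-3}$, put $I^\pm\varphi(z)=\int j_s^\pm(z,y)\varphi(y)\,dy$. Define $I_0$ in the same way with $j_0$.

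Since $\tau\rho^3\varepsilon^{-9/8}\le\rho$, the error kernel has integral $O(\rho)$ both against $\varpi(dz)$ and against $dy$ on that interval. Schur's test gives
$$\|I^\pm\varphi\|_{L^2(\varpi)}\lesssim\|\varphi\|_2,\qquad\|(I^\pm\mp I_0)\varphi\|_{L^2(\varpi)}\lesssim\rho\|\varphi\|_2,\qquad\|I^\pm\varphi\|_\infty\lesssim\|\varphi\|_1 .\tag{5.6}$$

### 5.5 Long scales

Fix an integer $|y_1|\le\Lambda_n+1$, and put $\bar A_s=\vartheta(\varepsilon^3(\cdot-y_1))A_s$. Let $P_d$ be the heat kernel of $\nu\partial_y^2$ at time $d=t-s+1$. For $|y-y_1|\le\varepsilon^{-5/2}$ define
$$X_s^y=P_d*\bar A_s(y),\qquad q_s^y(y')=P_d(y-y')\bar A_s(y')/X_s^y .$$
Thus $q_s^y$ is a probability density. We have $|\log A|\le3M$ and $d\lesssim\varepsilon^{-4}$. So all contributions from $|y'-y_1|\ge\varepsilon^{-3}/3$, including the derivatives of the cutoff, are $O(e^{-1/\varepsilon})$. We omit them.

By (B2), $\log X_t^y=g_t(y)+O(\rho)$. By the assumption on $H_0$,
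$$|\log X_0^y|\lesssim1,\qquad|\log X_0^y-\log X_0^{y'}|\lesssim\varepsilon|y-y'|^{1/2}+\rho .\tag{5.7}$$

**Bounds on $q$.** From $q^y\le2e^{6M}P_d(y-\cdot)$ we get, for each $j$,
$$\int q^y(y')|y'-y|^j\,dy'\lesssim(Md)^{j/2}.\tag{5.8}$$
By (B4), $q^y(y'+\mathsf r)\,q^y(y'-\mathsf r)\gtrsim q^y(y')^2$ for $\mathsf r\le\min(\sqrt d,\mathsf r_*)$. Hence $q^y(y'+\mathsf r)+q^y(y'-\mathsf r)\gtrsim q^y(y')$. Integrating in $\mathsf r$ gives
$$\|q^y\|_2^2\le\|q^y\|_\infty\lesssim d^{-1/2}+\mathsf r_*^{-1}\lesssim K^6d^{-1/2}.\tag{5.9}$$
The bootstrap will close because this bound does not involve $M$.

Since $\partial_yq^y=q^y\big(P_d'/P_d-\int q^yP_d'/P_d\big)$, the bounds (5.8) and (5.9) also give
$$\|q^y-q^{y'}\|_2^2\lesssim K^6d^{-1/2}\min\big(1,\,M|y-y'|^2/d\big).\tag{5.10}$$

**Decomposition of $\log X$.** The relative jumps of $X^y$ are $\mathsf x=\varepsilon^2I^\pm q^y(z)=O(\varepsilon^2)$. By (5.6), the sum of their squares over all sites is $O(\varepsilon^2\|q^y\|_2^2)$. Itô's formula and (5.5) split $\log X_s^y-\log X_0^y$ into three parts.

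1. A martingale with jumps $\log(1+\mathsf x)$ and bracket rate $O(\varepsilon^2\|q^y\|_2^2)$.
2. The compensator of $\sum(\log(1+\mathsf x)-\mathsf x)$, which has rate $O(\varepsilon^2\|q^y\|_2^2)$.
3. Drifts with rates $\int q^y\,b_j\,P_d^{(j)}/P_d$, for $j=0,1,2$.

By (5.8), the $j$-th drift rate is $O(\|b_j\|_\infty(M/d)^{j/2})$, and its derivative in $y$ is $O(\|b_j\|_\infty(M/d)^{(j+1)/2})$. Integrate in time. The drift with $j=2$ is $O(\rho K^8)$. The drifts with $j=0,1$ are $o(1)$ and have Lipschitz constant $O(\varepsilon^2)$ in $y$, so their increments are $O(\varepsilon|y-y'|^{1/2})$.

We apply (5.1) to the martingales stopped at $\zeta$, with a union bound over integers $y_1,y,y'$. Passing to real points costs $O(\rho)$, by (5.3).

**Proof of (B3).** By (5.9), $\varepsilon^2\int_0^t\|q_s^y\|_2^2\,ds\lesssim K^6$. So w.o.p. $|g_t(y)|\lesssim K^6=o(M)$.

**Proof of (B4).** Let $s_1=(t-\varepsilon^{-4}K^{-10})_+$. By (5.9),
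$$\varepsilon^2\int_{s_1}^t\|q_s^y\|_2^2\,ds\lesssim K^{-5}+K^{-4}.$$
So w.o.p. $g_t(y)=\log X_{s_1}^y+o(1)$.

If $s_1=0$, then (5.7) gives (B4). Otherwise we use $\partial_y^2\log(P_d*\bar A)\ge-1/(2\nu d)$, which holds for any nonzero nonnegative $\bar A$. It shows that the second differences of $\log X_{s_1}$ with step at most $\mathsf r_*$ are at least $-C\mathsf r_*^2\varepsilon^4K^{10}=-CK^{-2}$.

**Proof of (B2).** Let $\mathsf r=|y-y'|\ge K^{18}$. If $\mathsf r\ge\varepsilon^{-5/2}/2$, the claim follows from (B3). Otherwise subtract the decompositions at $y$ and $y'$.

By (5.6) and (5.10), the difference of the martingales has bracket at most
$$C\varepsilon^2K^6\int_0^td^{-1/2}\min(1,M\mathsf r^2/d)\,ds\lesssim\varepsilon^2K^6M^{1/2}\mathsf r .$$
By Cauchy–Schwarz, the difference of the compensators is at most
$$C\varepsilon^2\int_0^t\big(\|q^y\|_2+\|q^{y'}\|_2\big)\|q^y-q^{y'}\|_2\,ds\lesssim\varepsilon^2K^6\int_0^td^{-1/2}\Big(\frac{M\mathsf r^2}d\Big)^{1/4}ds\lesssim\varepsilon K^8\mathsf r^{1/2}.$$
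Adding (5.7) and the drifts, we obtain w.o.p.
$$|g_t(y)-g_t(y')|\lesssim\varepsilon K^8\mathsf r^{1/2}+\rho K^8\lesssim K^{-1}\rho\,\mathsf r^{1/2}.$$

This proves $\mathbf B_1(t,\Lambda_n)$, and hence Proposition 5.1. ∎

## 6. Proof of Theorem 1(b)

Put $Z_t^\varepsilon(y)=A_{(t/\varepsilon^4)\wedge\zeta}(y/\varepsilon^2)$. We show that $Z^\varepsilon$ converges to the solution of (1.1), using two known facts.

* **Uniqueness** [BG, §4]. Let $Z$ be continuous, with $Z_0=e^{\lambda H_0}$ and $\mathbb EZ_t(y)^2\le Ce^{C|y|}$ on $[0,T]$. Suppose that for each $\varphi\in C_c^\infty(\mathbb R)$,
$$(Z_t,\varphi)-(Z_0,\varphi)-\nu\int_0^t(Z_s,\varphi'')\,ds$$
is a martingale with bracket $\lambda^2\sigma^2\int_0^t(Z_s^2,\varphi^2)\,ds$. Then $Z$ has the law of the solution of (1.1).
* **Positivity** [Mu]. Almost surely, this solution is strictly positive everywhere.

**Moments.** Take $y_1=0$ in §5.5, and define
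$$Y_t(y)=P_{t+1}*\bar A_0(y)+\sum_j\int_0^{t\wedge\zeta}P^{(j)}_{t-s+1}*(b_j\bar A_s)(y)\,ds+N_t(y).$$
Here $N_t(y)$ is the integral of $P_{t-s+1}(y-\cdot)$ against the martingale part of $\bar A$, up to time $t\wedge\zeta$. By (5.5) and (B2), $Y_t(y)=(1+O(\rho))A_t(y)$ for $t\le\zeta$ and $|y|\le\varepsilon^{-5/2}$.

Fix $p\ge8$, and let $\mathsf a_s(y)$ be the $L^p(\mathbb P)$ norm of $\bar A_s(y)\mathbf 1_{s<\zeta}$. Let $N$ be the integral of a deterministic kernel $\varphi_s(y)$ against the stopped martingale part of $\bar A$. By (5.1), (5.6) and Minkowski's inequality,
$$\|N\|_{L^p}^2\lesssim\varepsilon^2\iint\varphi_s^2\,\mathsf a_s^2\,dy\,ds+\varepsilon\sup_s\int\varphi_s^2\,\mathsf a_s^2\,dy .\tag{6.1}$$
The last term comes from
$$\mathbb E\sum|\Delta N|^p\lesssim\int\mathbb E\big(\varepsilon\|\varphi_s\bar A_s\|_2\mathbf 1_{s<\zeta}\big)^p\,ds$$
and $\varepsilon^{2-8/p}\le\varepsilon$.

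Let $\Phi(t)=\sup_{s\le t,\,y}e^{-\varepsilon^2|y|}\mathsf a_s(y)$. By (B3) it is finite, and the points $|y|\ge\varepsilon^{-5/2}$ contribute at most $1$. From (6.1) and the bounds on the $b_j$,
$$\Phi(t)^2\lesssim1+\varepsilon^{0.02}\,\Phi(t)^2+\varepsilon^2\int_0^t(t-s)^{-1/2}\Phi(s)^2\,ds .$$
The singular Gronwall lemma, in the time variable $\varepsilon^4t$, gives $\Phi(t_*)\lesssim1$.

**Tightness.** Restrict to $|y|,|y'|\le C\varepsilon^{-2}$, and put $\mathsf d=\varepsilon^4|t-t'|+\varepsilon^2|y-y'|$. The usual bounds on increments of the heat kernel, together with (6.1), give
$$\|Y_t(y)-Y_{t'}(y')\|_{L^p}\lesssim\mathsf d^{1/8}+\varepsilon^{0.01}.$$
Distinct points of the grid $\{t_n\}\times\mathbb Z$ satisfy $\mathsf d\ge\varepsilon^5$. So on this grid the right side is $O(\mathsf d^{1/500})$. Since $p$ is arbitrary, Kolmogorov's criterion applies to the interpolation of $Y$ from the grid. Between grid points, $\log A$ varies by $O(\rho)$. With Proposition 5.1, this shows that $Z^\varepsilon$ is tight for locally uniform convergence, with continuous limits.

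**The drift.** Test (5.5) against $\varphi_\varepsilon=\varepsilon^2\varphi(\varepsilon^2\cdot)$. Let $A^*$ be the supremum of $A$ over $s\le\zeta$ and the support of $\varphi_\varepsilon$. It is tight. The terms containing the $b_j$ contribute at most
$$C\varepsilon^{-4}\big(\rho\varepsilon^4+\rho^3\varepsilon^2+\varepsilon^{4.01}\big)A^*,$$
which tends to $0$ in probability. The martingale term is bounded in every $L^p$, by (6.1).

**The bracket.** The bracket rate of this martingale is
$$\varepsilon^2\sum_\pm\int\big(I^\pm(\varphi_\varepsilon A)\big)^2d\kappa_\pm=\varepsilon^2\int\big(I_0(\varphi_\varepsilon A)\big)^2\,d(\kappa_++\kappa_-)+O(\rho\varepsilon^4)(A^*)^2,$$
by (5.6). Consider a strip $|y-y_1|\le2$, for any $y_1$. By (B2) and Lemma 4.3, on this strip
$$I_0(\varphi_\varepsilon A)(x,y)=-\lambda\,(\varphi_\varepsilon A)(y_1)\,\psi(x-h_s(y_1))+O(\rho\varepsilon^2A^*).$$
The error and its derivatives decay rapidly, both in $x-h_s(y_1)$ and in the distance from $y_1$ to the support of $\varphi_\varepsilon$. Strips with $|y_1|>\varepsilon^{-3}$ are negligible. On the others, admissibility gives
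$$\big|\kappa_++\kappa_--\Gamma(\cdot-h_s(y_1))\big|_{(x,y_1)}\lesssim\rho\langle x-h_s(y_1)\rangle^{1/2}.$$
Integrating over a partition of unity in $y_1$, we find that the bracket rate is
$$\varepsilon^2\lambda^2\sigma^2\int\varphi_\varepsilon^2A^2\,dy+O(\rho\varepsilon^4)(A^*)^2=\varepsilon^4\Big[\lambda^2\sigma^2\big((Z^\varepsilon)^2,\varphi^2\big)+O(\rho)(A^*)^2\Big].$$

The moment bounds give uniform integrability of the martingales and their brackets. So every limit point solves the martingale problem, and $Z^\varepsilon$ converges in law to $Z$.

Finally, w.o.p. $h-c_\varepsilon t=\lambda^{-1}\log A+O(\rho)$. Since $Z$ is strictly positive, the continuous mapping theorem gives Theorem 1(b). ∎

## 7. Proof of Theorem 2

Delete the variable $y$ throughout, and take $\lambda=1$. The proof of Lemma 2.1 with $k=0$ gives $\Sigma_tw=(\psi,w)V'$ and (2.1). So $S_t=\Pi R_t$ decays exponentially, and every local form has a local corrector.

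Lemma 4.1 holds with the same proof. Removing degrees $1$ and $2$ by correctors gives a local polynomial $\chi=1+\chi_1+\chi_2$ and a constant $c_1$ with
$$\mathcal G\chi=c_1\varepsilon^2\chi+O(\rho^3).$$
Lemma 4.3 holds with $j_0=-\psi$.

In Section 5, take $t_*$ of order $T\varepsilon^{-2}$. Keep (B1), and replace (B2)–(B4) by $|h_t|\le i\varepsilon^{-4}$. Section 5.3 improves (B1), and iterating (5.4) gives $|h_t|\lesssim1+t$. So w.o.p. $w_t$ is admissible up to time $t_*$.

Up to time $\zeta$, the process $h_t-ct+\log\chi(w_t)$ therefore has jumps $O(\varepsilon^2)$, bracket rate $\varepsilon^2(\sigma^2+O(\rho))$, and drift $\varepsilon^2(c_1-\sigma^2/2)+O(\rho^3)$. Since $\log\chi=O(\rho)$ and $\rho^3=o(\varepsilon^2)$, the martingale central limit theorem gives the result, with $\bar v=c_1-\sigma^2/2$. ∎

## References

[AG] R. Aron, J. Globevnik, Analytic functions on $c_0$, *Rev. Mat. Univ. Complut. Madrid* 2 (1989).

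[AKQ] T. Alberts, K. Khanin, J. Quastel, The intermediate disorder regime for directed polymers in dimension 1+1, *Ann. Probab.* 42 (2014).

[AN] Z. Agathe-Nerine, Stability of wandering bumps for Hawkes processes interacting on the circle, arXiv:2307.05982.

[BG] L. Bertini, G. Giacomin, Stochastic Burgers and KPZ equations from particle systems, *Comm. Math. Phys.* 183 (1997).

[BH] M. van den Bosch, H. J. Hupkes, Local phase tracking and metastability of planar waves in stochastic reaction-diffusion systems, arXiv:2504.09350.

[CDLO] J. Chevallier, A. Duarte, E. Löcherbach, G. Ost, Mean field limits for nonlinear spatially extended Hawkes processes with exponential memory kernels, *Stochastic Process. Appl.* 129 (2019).

[DOPT] A. De Masi, E. Orlandi, E. Presutti, L. Triolo, Glauber evolution with Kac potentials I, *Nonlinearity* 7 (1994).

[DT] A. Dembo, L.-C. Tsai, Weakly asymmetric non-simple exclusion process and the Kardar–Parisi–Zhang equation, *Comm. Math. Phys.* 341 (2016).

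[EFHP] A. Etheridge, R. Forien, T. Hughes, S. Penington, Fluctuations for fully pushed stochastic fronts, arXiv:2604.00128.

[EM] G. B. Ermentrout, J. B. McLeod, Existence and uniqueness of travelling waves for a neural network, *Proc. Roy. Soc. Edinburgh A* 123 (1993).

[EN] K.-J. Engel, R. Nagel, *One-Parameter Semigroups for Linear Evolution Equations*, Springer, 2000.

[FLS] T. Funaki, C. Landim, S. Sethuraman, Linear fluctuation of interfaces in Glauber–Kawasaki dynamics, arXiv:2412.04015.

[GJ] P. Gonçalves, M. Jara, Nonlinear fluctuations of weakly asymmetric interacting particle systems, *Arch. Ration. Mech. Anal.* 212 (2014).

[HQ] M. Hairer, J. Quastel, A class of growth models rescaling to KPZ, *Forum Math. Pi* 6 (2018).

[K] T. Kapitula, Multidimensional stability of planar travelling waves, *Trans. Amer. Math. Soc.* 349 (1997).

[KPZ] M. Kardar, G. Parisi, Y.-C. Zhang, Dynamic scaling of growing interfaces, *Phys. Rev. Lett.* 56 (1986).

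[LP] E. Luçon, C. Poquet, Neural field equations and Hawkes processes: long-term stability of traveling wave profiles in the neutral case, arXiv:2507.19236.

[Mu] C. Mueller, On the support of solutions to the heat equation with noise, *Stochastics Stochastics Rep.* 37 (1991).

[PSV] G. Papanicolaou, D. Stroock, S. R. S. Varadhan, Martingale approach to some limit theorems, *Duke Univ. Math. Ser.* III (1977).

[QS] J. Quastel, H. Spohn, The one-dimensional KPZ equation and its universality class, *J. Stat. Phys.* 160 (2015).

[RW] B. de Rijk, J. van Winden, Stability and dynamics of planar fronts in reaction-diffusion systems under nonlocalized perturbations, arXiv:2601.05832.

[Y] K. Yang, KPZ equation from a class of nonlinear SPDEs in infinite volume, arXiv:2507.10545.
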